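# A Lee–Yang theorem for two-dimensional Coulomb gases

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the planar Coulomb gas, in an arbitrary external field, has a stable generating polynomial at every inverse temperature $0<\beta\le2$. The range is sharp. Thus the number of particles in any Borel set is a sum of independent Bernoulli variables, as for determinantal processes. For the one-component plasma with $0<\beta\le2$ we deduce the thermodynamic limit, exponential (Debye) screening, the perimeter law with a local central limit theorem, and the Jancovici–Lebowitz–Manificat law with sharp constants. On the line, a separate argument gives the local central limit theorem for $\mathrm{Sine}_\beta$ for every $\beta>0$.

## 1. Results

Forrester and Lebowitz [FL] proved a local central limit theorem (LCLT) for Hermitian determinantal processes. They used the fact that the generating function of a particle count has only real zeros. They expected the LCLT to hold for general $\beta$, but had no way to locate the zeros when $\beta\ne2$. Even the GOE was left open.

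Write $\Delta(x)=\prod_{i<j}|x_i-x_j|$. Let $\mu$ be a $\sigma$-finite Borel measure on $\mathbb C$ with
$$0<Z_N(\mu):=\frac1{N!}\int\Delta^\beta\,d\mu^{\otimes N}<\infty .$$
The *$(N,\mu)$-gas* is the random $N$-point set $X$ with law proportional to $\Delta^\beta d\mu^{\otimes N}$. We write $X(A)$ for the number of points in $A$. This includes all $\beta$-ensembles on the line and on the circle. A polynomial is *stable* if it is nonzero whenever all its variables have positive imaginary part.

**Theorem 1.** *Let $0<\beta\le2$. For distinct $x_1,\dots,x_m\in\mathbb C$ and $1\le n\le m$, the polynomial*
$$\sum_{|S|=n}\ \prod_{\substack{i<j\\ i,j\in S}}|x_i-x_j|^\beta\ \prod_{i\in S}z_i\tag{1}$$
*is stable. Consequently, for every gas and every Borel partition $A_1,\dots,A_r$ of $\mathbb C$, the polynomial $\mathbb E\prod_j z_j^{X(A_j)}$ is stable.*

In the terminology of [BBL], the gas is *strongly Rayleigh*. The theorem fails for every $\beta>2$. Take $n=2$, give the points $\pm1$ the variable $z$, and give $\pm i$ the value $1$. Then (1) becomes $2^\beta(z^2+1)+4\cdot2^{\beta/2}z$, which has non-real zeros.

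**Corollary 2.** *Let $X$ be a gas with $0<\beta\le2$.*

*(a) The counts in disjoint Borel sets are negatively associated: nondecreasing functions of disjoint families of these counts have nonpositive covariance.*

*(b) Every count $Y=X(A)$ is distributed as a sum of independent Bernoulli variables. If its variance is $\sigma^2>0$, then, with an absolute constant $C$,*
$$\sup_k\Big|\sigma\,\mathbb P(Y=k)-\tfrac1{\sqrt{2\pi}}e^{-(k-\mathbb EY)^2/2\sigma^2}\Big|\le\frac C\sigma,\tag{2}$$
$$\big|\log\mathbb Ee^{t(Y-\mathbb EY)}-\sigma^2t^2/2\big|\le C\sigma^2|t|^3\qquad(t\in\mathbb C,\ |t|\le\tfrac12).\tag{3}$$
*Both bounds persist for limits in distribution of such counts.*

The *one-component plasma* $X_N$ is the gas with $\mu=e^{-\beta|x|^2/2}dx$. At $\beta=2$ it is the Ginibre ensemble.

**Theorem 3.** *Let $0<\beta\le2$. There is an isometry-invariant point process $X_\infty$ of intensity $1/\pi$, and there are constants $c,C>0$ depending on $\beta$, such that:*

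*(a) If $\delta>0$ and $|a_N|^2\le(1-\delta)N$, then $X_N-a_N\to X_\infty$ in total variation on every bounded set.*

*(b) The two-point function of $X_\infty$ is $\pi^{-2}-\kappa(x-y)$, where*
$$0\le\kappa(x)\le Ce^{-c|x|},\qquad\int\kappa=\frac1\pi,\qquad\int|x|^2\kappa=\frac2{\pi\beta}.$$

*(c) For events $E,F$ determined by the points in disjoint Borel sets $A,B$ respectively,*
$$|\mathbb P(E\cap F)-\mathbb P(E)\mathbb P(F)|\le C|A|e^{-c\operatorname{dist}(A,B)}.$$

Put $c_\beta=\pi^{-1}\int|x|\kappa(x)\,dx>0$, and let $B_R$ be the disc of radius $R$ about $0$.

**Theorem 4.** *Let $0<\beta\le2$.*

*(a) For a bounded domain $A$ with piecewise $C^1$ boundary, $\operatorname{Var}X_\infty(RA)\sim c_\beta R\operatorname{Per}(A)$ as $R\to\infty$. The LCLT (2) therefore holds with error $O(R^{-1/2})$.*

*(b) For every Borel set $A\subset\{|x|^2\le(1-\delta)N\}$, the mean and variance of $X_N(A)$ differ from those of $X_\infty(A)$ by at most $4/(\beta\delta)$. Thus (a) also holds in the bulk of the finite plasma, up to the macroscopic scale.*

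*(c) As $R\to\infty$,*
$$-\log\mathbb P\big(|X_\infty(B_R)-R^2|\ge R^\alpha\big)\sim
\begin{cases}\dfrac{1}{4\pi c_\beta}R^{2\alpha-1},&\frac12<\alpha<1,\\[6pt]
\dfrac\beta{12}R^{3\alpha-2},&1<\alpha<2,\\[6pt]
\dfrac\beta4(\alpha-2)R^{2\alpha}\log R,&\alpha>2.\end{cases}$$

**Theorem 5.** *Let $\beta>0$ be arbitrary, let $\mu$ be supported on $\mathbb R$, and let $J$ be an interval. Then the law of $X(J)$ is log-concave. In particular, if $Y_L$ counts the points of the unit-intensity $\mathrm{Sine}_\beta$ process in $[0,L]$ and $s_L^2=2\log L/(\beta\pi^2)$, then*
$$\sup_k\Big|s_L\,\mathbb P(Y_L=k)-\tfrac1{\sqrt{2\pi}}e^{-(k-L)^2/2s_L^2}\Big|\longrightarrow0\qquad(L\to\infty).$$

### Previous results

**Zeros.** The case $\beta=2$ of Theorem 1 is classical; see [BBL]. The case of real points with $\beta=1$ follows from Purbhoo's theorem on totally nonnegative matrices [P]. I know of no earlier result of this kind for other $\beta$, or for planar configurations with $\beta\neq2$.

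**The plasma.** The perimeter law and Gaussian charge fluctuations go back to Martin and Yalcin [MY], under clustering hypotheses. The law in Theorem 4(c) was predicted in [JLM]. The case $\beta=2$ is exactly solvable.

For general $\beta$, the known results include the CLT for smooth statistics [LS, BBNY], subsequential limits [AS], and overcrowding bounds [T]. Leblé [L] proved that the number variance of bulk discs is $O(R^2/\log^cR)$. Variance upper bounds are transferred from smooth to discontinuous statistics in [V].

The recent preprint [F] establishes a fluid phase. I have seen only parts of it. As I understand it, it concerns small $\beta$, and I claim no priority for Theorems 3 and 4 in that range. The proofs here cover all of $(0,2]$ and use no expansion in $\beta$.

**The line.** CLTs for counts at general $\beta$ are in [K, KVV, BMP]. For the circular ensemble, [CMNN] gives precise asymptotics of the characteristic function of arc counts near the origin. An LCLT requires control at all frequencies.

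### Idea of the proof

At $\beta=2$, stability comes from a determinant, and it survives conditioning on the number of particles in a set. Many particles confined to a circle, with a neutralizing background, act as a conducting disc. Many small conducting discs act as a dielectric. A dielectric constant $1+\chi$ turns $\beta=2$ into $\beta=2/(1+\chi)$.

We use the following standard facts [W]. The polynomials that are stable or zero are closed under:

- coefficientwise limits with bounded degree;
- identifying variables, and positive scaling, real translation or real specialization of a variable;
- differentiation, and hence extraction of a coefficient;
- the inversion $P\mapsto z^dP(-1/z)$, where $d\ge\deg_zP$.

If $a+bz+cw+dzw$ is real and stable or zero, then $bc\ge ad$.

## 2. Proof of Theorem 1

Fix $x_1,\dots,x_m$ and $n$. For an $n$-subset $S$, put
$$\Delta_S=\Delta((x_i)_{i\in S}),\qquad u_S(x)=\sum_{i\in S}\log|x-x_i|.$$
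Call positive weights $(W_S)$ *stable* if $\sum_SW_S\prod_{i\in S}z_i$ is stable.

For vector fields on the plane, put $\langle p,q\rangle=\frac1{2\pi}\int p\cdot q$. Let $\mathcal G$ be the space of square-integrable gradients, which is the closure of $\nabla C_c^\infty$. Let $\Pi$ be the orthogonal projection onto $\mathcal G$.

Write $U^\nu=\int\log|\cdot-y|\,d\nu(y)$. If $\nu$ has total mass zero and smooth densities on finitely many circles, then $\nabla U^\nu\in\mathcal G$ and
$$\langle\nabla h,\nabla U^\nu\rangle=-\int h\,d\nu\qquad(\nabla h\in\mathcal G).\tag{4}$$

### 2.1 Conducting discs

Let $D$ be a union of disjoint closed discs $D_1,\dots,D_K$, with $K\ge1$, containing no $x_i$. Define
$$\mathcal E_D(u)=\min\{\|g\|^2:\ g\in\mathcal G,\ g=\nabla u\text{ on }D\}.$$

**Lemma 6.** *The weights $\Delta_S^2\exp\mathcal E_D(u_S)$ are stable.*

*Proof.* Let $a_k$ be the centre of $D_k$, and let $\sigma_k$ be the uniform probability measure on $\partial D_k$. For an integer $M\geq1$, put $N=n+KM$ and
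$$\lambda=\sum_iz_i\prod_l|x_i-a_l|^{-2M}\,\delta_{x_i}+\sum_kw_k\prod_{l\ne k}|y-a_l|^{-2M}\,\sigma_k(dy).$$
Andréief's identity gives
$$\frac1{N!}\int\Delta^2\,d\lambda^{\otimes N}=\det\Big(\int y^a\bar y^b\,d\lambda\Big)_{0\le a,b<N}.$$
If all $z_i,w_k$ lie in the upper half-plane, this matrix has positive definite imaginary part and is invertible. So the polynomial is stable.

Extract the coefficient of $\prod_kw_k^M$. By the mean value property of the logarithm, we obtain, up to a positive factor independent of $S$, the stable weights
$$\Delta_S^2\,\mathbb Ee^{V},\qquad V=2\sum_k\int u_S\,d\xi_k+\sum_{k\ne l}\int U^{\xi_k}d\xi_l.\tag{5}$$
Here $\xi_k=\sum_{j=1}^M\delta_{y_{kj}}-M\sigma_k$, and the configurations $(y_{kj})_j$ are independent circular unitary ensembles on the circles $\partial D_k$. We now let $M\to\infty$.

*Coordinates.* List the functions $j^{-1/2}\cos j\theta$ and $j^{-1/2}\sin j\theta$, $j\ge1$, on the $K$ circles as $e_1,e_2,\dots$, in order of increasing $j$. If $e_p$ has frequency $j$ on circle $k$, put $\nu_p=2je_p\sigma_k$ and $\zeta_p=\int e_p\,d\xi_k$. Then $\int e_p\,d\nu_q=\delta_{pq}$, and $U^{\nu_p}=-e_p$ on circle $k$. Fourier expansion gives
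$$V=2b\cdot\zeta+\zeta\cdot A\zeta,\qquad b_p=\int u_S\,d\nu_p,$$
where $A_{pq}=\int U^{\nu_p}d\nu_q$ if $p,q$ belong to different circles, and $A_{pq}=0$ otherwise. By real analyticity, $|b_p|\le Ce^{-cp}$ and $|A_{pq}|\le Ce^{-c(p+q)}$.

By (4), $I-A$ is the Gram matrix of the fields $\nabla U^{\nu_p}$. A null vector $v\in\ell^2$ satisfies $v=Av$, so it decays exponentially. The measure $\sum v_p\nu_p$ then has zero field, which forces $v=0$. Since $A$ is compact, $A\le\alpha I$ for some $0\le\alpha<1$.

*The Gaussian limit.* For finitely supported real $s$, the strong Szegő theorem [S, Ch. 6] gives
$$\mathbb Ee^{2s\cdot\zeta}\uparrow e^{|s|^2}\qquad(M\to\infty).\tag{6}$$
The convergence is monotone because a ratio of consecutive Toeplitz determinants is at least the geometric mean of the symbol, which is $1$ here. So the $\zeta_p$ converge jointly to independent $\mathcal N(0,\frac12)$ variables $\gamma_p$, and $\mathbb E\zeta_p^2\le\frac12$. By truncation, $V$ converges in law to $2b\cdot\gamma+\gamma\cdot A\gamma$.

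To prove uniform integrability, choose a finite upper-left block of $A$ such that the remaining entries have absolute sum less than $(1-\alpha)/2$. Use $A\le\alpha I$ on the block and $2|\zeta_p\zeta_q|\le\zeta_p^2+\zeta_q^2$ outside it. For the linear term, use $2|\zeta_p|\le\delta\zeta_p^2+\delta^{-1}$ with small $\delta$. This gives
$$V\le C+\sum_p\lambda_p\zeta_p^2,\qquad\lambda_p\ge0,\quad\sum_p\lambda_p<\infty,\quad\sup_p\lambda_p<1.$$
Choose $r>1$ with $r\sup\lambda_p<1$. Write $e^{r\lambda_p\zeta_p^2}=\mathbb E_\gamma e^{2\sqrt{r\lambda_p}\gamma_p\zeta_p}$, with $\gamma$ independent of $\zeta$. Then (6) and monotone convergence give
$$\sup_M\mathbb Ee^{rV}\le e^{rC}\prod_p(1-r\lambda_p)^{-1/2}<\infty.$$
Therefore
$$\mathbb Ee^V\longrightarrow\det(I-A)^{-1/2}\exp\big(b\cdot(I-A)^{-1}b\big).$$
The determinant does not depend on $S$.

*The exponent.* The vector $v=(I-A)^{-1}b=b+Av$ decays exponentially. Put $\nu=\sum v_p\nu_p$ and $h=-U^\nu$. Then $b\cdot v=\|\nabla h\|^2$, and $\int h\,d\nu_p=\int u_S\,d\nu_p$ for all $p$. So $h-u_S$ is constant on each circle and, being harmonic inside, on each disc.

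Any other admissible field differs from $\nabla h$ by the gradient of a function constant on each disc. That difference is orthogonal to $\nabla h$ by (4), since $\nu$ has mass zero on each circle. Hence $b\cdot v=\mathcal E_D(u_S)$. Passing to the limit in (5) proves the lemma. ∎

### 2.2 A dielectric

Let $\Omega$ be a nonempty bounded open set whose closure contains no $x_i$. For $\chi>0$, define
$$\mathcal F_\Omega(u)=\min_{g\in\mathcal G}\big\{\|g\|^2+\chi\|1_\Omega(\nabla u-g)\|^2\big\}.$$

**Lemma 7.** *The weights $\Delta_S^2\exp\mathcal F_\Omega(u_S)$ are stable.*

*Proof.* We use the coated discs of Hashin and Shtrikman [HS]. Define $f\in(0,1)$ by $\chi=2f/(1-f)$. By Vitali's covering theorem, there are finitely many disjoint closed discs $C_k\subset\Omega$, with centres $a_k$ and radii $R_k\le\varepsilon$, that cover $\Omega$ up to area $\varepsilon$. Let $D_k$ be the concentric disc of radius $\sqrt fR_k$. By Lemma 6, it suffices to show that $\mathcal E_D(u)\to\mathcal F_\Omega(u)$ as $\varepsilon\to0$, for $u=u_S$.

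*Upper bound.* Let $\gamma_k$ equal $1$ on $D_k$, equal $\frac f{1-f}(R_k^2|x-a_k|^{-2}-1)$ on $C_k\setminus D_k$, and vanish elsewhere. For a constant vector $p$, the function $\gamma_k\,p\cdot(x-a_k)$ is harmonic in the annulus. Green's formula gives
$$\int\big|\nabla\big(\gamma_k\,p\cdot(x-a_k)\big)\big|^2=|p|^2|D_k|\Big(1+\frac{1+f}{1-f}\Big)=\chi|p|^2|C_k|.\tag{7}$$

Fix $v\in C_c^\infty$, and put $h=u-v$ and $\psi=\sum_k\gamma_k(h-h(a_k))$. The field $\nabla(v+\psi)$ is admissible for $\mathcal E_D(u)$. Since $\psi=O(\varepsilon)$, integration by parts gives $\langle\nabla v,\nabla\psi\rangle\to0$. Replacing $h-h(a_k)$ by its linear part changes $\nabla\psi$ by $O(\varepsilon)$. So (7) gives $\|\nabla\psi\|^2\to\chi\|1_\Omega\nabla h\|^2$. Taking the infimum over $v$ yields $\limsup\mathcal E_D(u)\le\mathcal F_\Omega(u)$.

*Lower bound.* Let $g_*$ be the minimizer for $\mathcal F_\Omega(u)$, and put $q=\chi1_\Omega(\nabla u-g_*)$. The Euler–Lagrange equation is $g_*=\Pi q$. Hence
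$$\mathcal F_\Omega(u)=2\langle q,\nabla u\rangle-\|\Pi q\|^2-\chi^{-1}\|q\|^2.\tag{8}$$
Let $q_k$ be the mean of $q$ on $C_k$, and put
$$\bar q=\sum_kq_k1_{C_k},\qquad d_k=q_k(f^{-1}1_{D_k}-1_{C_k}),\qquad d=\sum_kd_k.$$
Then $\bar q\to q$ in $L^2$. Also $d\to0$ weakly, since it is bounded in $L^2$ and has mean zero on each $C_k$.

For a disc $B$ with centre $a$ and radius $R$, the field $\Pi(p1_B)$ is the gradient of
$$\tfrac12\,p\cdot(x-a)\min(1,R^2|x-a|^{-2}).$$
It follows that $\Pi d_k$ vanishes outside $C_k$, and that
$$\|\Pi d_k\|^2=\langle\Pi d_k,d_k\rangle=\tfrac12(f^{-1}-1)\|q_k1_{C_k}\|^2.$$
Thus $\|\Pi d\|^2=\chi^{-1}\|\bar q\|^2$.

The field $q'=\bar q+d$ is supported in $D$. So every $g$ admissible for $\mathcal E_D(u)$ satisfies
$$\|g\|^2\ge2\langle\Pi q',g\rangle-\|\Pi q'\|^2=2\langle q',\nabla u\rangle-\|\Pi q'\|^2.$$
The right side converges to (8). ∎

### 2.3 Filling the plane

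Let $\beta<2$, and choose $\chi$ with $\chi/(1+\chi)=1-\beta/2$. For small $\eta$, let $\Omega$ be the open disc $B_{1/\eta}$ with the closed discs of radius $\eta$ about all the $x_i$ removed. Put
$$\tilde u_S(x)=\sum_{i\in S}\log\max(|x-x_i|,\eta)-n\log\max(|x|,1/\eta).$$
Then $\nabla\tilde u_S=\nabla u_S$ on $\Omega$, and $\|1_{\Omega^c}\nabla\tilde u_S\|^2=O(\eta^2)$. By (4),
$$\|\nabla\tilde u_S\|^2=-2\log\Delta_S+(n+n^2)\log(1/\eta).$$
The pointwise inequality $|g|^2+\chi|p-g|^2\ge\frac\chi{1+\chi}|p|^2$ gives a lower bound for $\mathcal F_\Omega(u_S)$. The trial field $g=\frac\chi{1+\chi}\nabla\tilde u_S$ gives a matching upper bound. Hence
$$\mathcal F_\Omega(u_S)=(1-\beta/2)\|\nabla\tilde u_S\|^2+O(\eta^2).$$
The stable weights of Lemma 7 are therefore $C_\eta\Delta_S^\beta(1+O(\eta^2))$, with $C_\eta$ independent of $S$. Letting $\eta\to0$ proves that (1) is stable. The case $\beta=2$ follows by continuity.

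Now consider a general gas. By monotone convergence we may assume that $\mu$ is finite with bounded support. Cut each $A_j\cap\operatorname{supp}\mu$ into finitely many pieces of small diameter, and move the mass of each piece to one of its points. Since $\Delta^\beta$ is uniformly continuous on bounded sets, the law of $(X(A_j))_j$ converges as the diameters tend to zero. For a finitely supported measure, the generating polynomial is obtained from (1) by scaling and identifying variables. This proves Theorem 1. ∎

**Proof of Corollary 2.** A law on $\{0,1\}^m$ with stable generating polynomial is negatively associated [BBL, Theorem 4.9]. The discretization above gives (a).

The polynomial $\mathbb Ez^Y$ is stable with nonnegative coefficients, so it factors into Bernoulli generating functions. Taylor expansion of each factor gives (3). The factorization also gives $|\mathbb Ee^{itY}|\le e^{-2\sigma^2\sin^2(t/2)}$ for real $t$. Fourier inversion then gives (2).

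Along a weakly convergent sequence of such counts, the means are bounded because $\sigma^2\le\mathbb EY$. Since $\mathbb Ee^{tY}\le e^{(e^t-1)\mathbb EY}$, all moments and exponential moments converge. ∎

## 3. Correlation inequalities

In Sections 3–5 we assume $0<\beta\le2$. Let $\mu=\omega\,dx$, where $\omega\ge0$ is continuous, not identically zero, and has all moments finite. The correlation functions are
$$\rho_N^\omega(x_1,\dots,x_k)=\Delta(x)^\beta\prod_i\omega(x_i)\ \frac{Z_{N-k}\big(\prod_i|\cdot-x_i|^\beta\mu\big)}{Z_N(\mu)},\tag{9}$$
and they vanish for $k>N$. Omitting $N$ and $\omega$, and using subscripts for arguments, define $\kappa$ and $\tau$ by
$$\rho_{12}=\rho_1\rho_2-\kappa_{12},\qquad\rho_{123}=\rho_1\rho_2\rho_3-\rho_1\kappa_{23}-\rho_2\kappa_{13}-\rho_3\kappa_{12}+\tau_{123}.$$

**Lemma 8.**

*(a) $\kappa_{12}\ge0$ and $\tau_{123}^2\le4\kappa_{12}\kappa_{13}\kappa_{23}$.*

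*(b) $\rho(x_1,\dots,x_k)\le\prod_i\rho(x_i)$.*

*(c) If $p$ is a nonzero complex polynomial of degree at most $d$, then $\rho_N^{|p|^\beta\omega}\le\rho_{N+d}^\omega$, for correlation functions of every order.*

*(d) If the mean of $X(A)$ increases by $h$ when $N$ is replaced by $N+1$, then its variance changes by at most $2h$.*

*Proof.* (a) Apply Theorem 1 to $\mu$ with atoms added at three distinct points. This shows that $\sum_{I\subset\{1,2,3\}}\rho_I\prod_{i\in I}t_i$ is stable, where $\rho_\emptyset=1$. Substitute $t_i=-1/(s_i+\rho_i)$ and clear denominators. The result is the stable polynomial
$$s_1s_2s_3-\kappa_{23}s_1-\kappa_{13}s_2-\kappa_{12}s_3-\tau_{123}.$$
Set $s_3=s\in\mathbb R$. The inequality $bc\ge ad$ gives $\kappa_{12}s^2+\tau_{123}s+\kappa_{13}\kappa_{23}\ge0$ for all real $s$, which proves (a). At distinct points, this argument does not use continuity of $\omega$.

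(b) This is negative association for small disjoint discs.

(c) Consider the $(N+1,\mu+\delta_y)$-gas. If $y$ is occupied, the other points form the $(N,|\cdot-y|^\beta\mu)$-gas. If $y$ is vacant, they form the $(N+1,\mu)$-gas. By negative association, a product of counts in disjoint sets avoiding $y$ has no larger expectation in the first case than in the second. This proves the case $d=1$, $p=x-y$. Letting $y\to\infty$ gives the case $d=1$, $p=1$. Factor $p$ and iterate.

(d) Let $G_N(z)=\mathbb Ez^{X(A)}$ for $N$ particles. The construction in (c), with $y\to\infty$, shows that $G_{N+1}(z)+wG_N(z)$ is stable. So the real rational function $F=G_{N+1}/G_N$ has nonnegative imaginary part in the upper half-plane. Therefore
$$F(z)=az+b-\sum_j\frac{c_j}{z+s_j},\qquad a,c_j,s_j\ge0.$$
It is positive and concave on $(0,\infty)$, with $F(1)=1$. Hence $h=F'(1)\in[0,1]$, and the formula gives $-2h\le F''(1)\le0$. The change in variance is $h-h^2+F''(1)$. ∎

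## 4. Proof of Theorem 3

Now let $\omega=e^{-\beta|x|^2/2}$.

### 4.1 The thermodynamic limit

By Lemma 8(c), each correlation function $\rho_N$ increases with $N$ to a limit $\rho$, a priori possibly infinite. We claim that for fixed $M$, $\delta\in(0,1)$ and $x_1,\dots,x_k$,
$$\liminf_{N\to\infty}\ \inf_{|a|^2\le(1-\delta)N}\rho_N(x_1+a,\dots,x_k+a)\ \ge\ \rho_M(x_1,\dots,x_k).\tag{10}$$

Take $p(x)=\sum_{j\le N-M}(\bar ax)^j/j!$ and $g(x)=|p(x)|e^{-(|x|^2+|a|^2)/2}$. With $s=(1-\delta)^{-1/2}$, bounding the tail of the exponential series gives
$$\big|g(x)-e^{-|x-a|^2/2}\big|\le s^{M-N}e^{s|a||x|-(|x|^2+|a|^2)/2}\le s^M\big((1-\delta)e^\delta\big)^{N/2}e^{-(|x|-s|a|)^2/2}.$$
The prefactor is exponentially small in $N$. So $g(a+\cdot)^\beta\to\omega$, uniformly in $a$, both pointwise and in $L^1$ with any polynomial weight. By (9), the correlation functions of the $M$-particle gas with weight $g(a+\cdot)^\beta$ converge to $\rho_M$. Since $g^\beta$ is proportional to $|p|^\beta\omega$, Lemma 8(c) proves (10).

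Integrate (10) over $a$, with $k=1$. As $\int\rho_N=N$, we get $\pi(1-\delta)\rho_M(x)\le1$. So $\rho_M(x)\le1/\pi$, and by Lemma 8(b) all $k$-point functions are at most $\pi^{-k}$.

For fixed $a$, (10) gives $\rho(\cdot+a)\ge\rho$. Applying this to $-a$ as well shows that $\rho$ is translation invariant. Invariance under rotations and reflections is inherited from $\rho_N$. For $a_N$ as in the theorem, (10) and $\rho_N\le\rho$ show that $\rho_N(\cdot+a_N)\to\rho$ pointwise.

The Janossy densities of a process on a bounded set $A$ are
$$\sum_{l\ge0}\frac{(-1)^l}{l!}\int_{A^l}\rho(x_1,\dots,x_k,y)\,dy.$$
The bound $\pi^{-k}$ and dominated convergence now give convergence in total variation to a process $X_\infty$ with correlation functions $\rho$. This proves (a).

By homogeneity of $\Delta$, the variable $\frac\beta2\sum_i|x_i|^2$ has the Gamma law with parameter $N+\beta N(N-1)/4$. Hence
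$$\int(|x|^2-N)\big(\rho_N(x)-\pi^{-1}1_{|x|^2\le N}\big)\,dx=N\Big(\frac2\beta-\frac12\Big).$$
The integrand is nonnegative, so
$$\int_{|x|^2\le(1-\delta)N}(\pi^{-1}-\rho_N)\le\frac2{\beta\delta}.\tag{11}$$
In particular, $X_\infty$ has intensity $1/\pi$.

### 4.2 An equation for the pair correlation

Write $\kappa_N(x)=\kappa_N(0,x)$, and let $\kappa,\tau$ be the limits of $\kappa_N,\tau_N$. Since the number of particles is fixed,
$$\int\kappa_N(x,y)\,dy=\rho_N(x),\qquad\int\tau_N(0,x,y)\,dy=2\kappa_N(x).$$
Conditioning on a particle at $0$ lowers the Gamma parameter above by exactly $1$. Thus
$$\int|y|^2\kappa_N(y)\,dy=2\rho_N(0)/\beta.$$
Since $\kappa_N\geq0$, this controls its tails. Lemma 8(a) and Cauchy–Schwarz then give $\int_{|y|>L}|\tau_N(0,x,y)|\,dy\le C/L$, uniformly in $x$ and $N$. Consequently
$$\int\kappa=\frac1\pi,\qquad\int|x|^2\kappa<\infty,\qquad\int\tau(0,x,y)\,dy=2\kappa(x).\tag{12}$$

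Put $K(x)=x/|x|^2$, viewed as a vector in $\mathbb R^2$. Differentiating (9) gives the first two BBGKY equations, in the sense of distributions:
$$\beta^{-1}\nabla\rho_N(x)=-x\rho_N(x)+\int K(x-y)\rho_N(x,y)\,dy,\tag{13}$$
$$\beta^{-1}\nabla_x\rho_N(0,x)=(K(x)-x)\rho_N(0,x)+\int K(x-y)\rho_N(0,x,y)\,dy.$$
Subtract $\rho_N(0)$ times the first from the second. For radial $F$, Newton's theorem gives $K*F(x)=K(x)\int_{|y|<|x|}F$. We obtain
$$\begin{aligned}-\beta^{-1}\nabla\kappa_N(x)={}&K(x)\Big[\rho_N(x)\int_{|y|>|x|}\kappa_N-\kappa_N(x)+\kappa_N(x)\int_{|y|<|x|}(\pi^{-1}-\rho_N)\Big]\\&+\int K(x-y)\tau_N(0,x,y)\,dy.\end{aligned}$$
The uniform bounds and tail estimates above let us pass to the limit. With $T(x)=\int_{|y|>|x|}\kappa$,
$$-\beta^{-1}\nabla\kappa(x)=K(x)\big[\pi^{-1}T(x)-\kappa(x)\big]+\int K(x-y)\tau(0,x,y)\,dy.\tag{14}$$
The $\kappa_N$ are locally equi-Lipschitz away from $0$, so $\kappa$ is continuous there. By (14), $\nabla\kappa$ is bounded on $\{|x|\ge1\}$.

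### 4.3 Exponential decay

Lemma 8(a) turns (14) into a closed inequality for $\kappa$. For $0<\varepsilon\le1$ and $L\ge0$, let $w$ be the radial function $w(r)=e^{\varepsilon\min(r,L)}$. Define
$$A(L)=\int(1+|x|)w\kappa,\qquad I=\frac1\pi\int wT=\int\kappa(y)\int_0^{|y|}2s\,w(s)\,ds\,dy,$$
$$J=\iint w(x)\,x\cdot K(x-y)\,\tau(0,x,y)\,dy\,dx.$$
By (12), $I$ and $A(L)$ are finite, and $A(L)$ is continuous in $L$.

We first bound $J$. Put $g=\sqrt{(1+|x|)w\kappa}$, $z=x-y$ and $k(z)=|z|^{-1}(1+|z|)^{-1/2}$. Considering the cases $|z|\le|y|$ and $|y|\le|z|$ separately gives
$$\frac1{|z|}\sqrt{\frac{|y|+|z|}{(1+|y|)(1+|z|)}}\le\sqrt2\,\big(k(y)+k(z)\big).$$
We also have $w(x)\le w(y)w(z)$ and $|\tau|\le2\sqrt{\kappa(x)\kappa(y)\kappa(z)}$. So $J$ converges absolutely, and
$$|J|\le2\sqrt2\iint g(y+z)g(y)g(z)\big(k(y)+k(z)\big)\,dy\,dz\le4\sqrt2\,A\int gk\le CA(1+\sqrt A).$$
The last step uses that $g$ is bounded and $k$ is integrable on the unit disc, while $k$ is square integrable outside it. The constant does not depend on $\varepsilon$ or $L$.

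Test (14) against the vector field $xw(x)$. A cutoff at infinity can be removed, because $w$ is bounded and $\kappa$ is integrable. We get
$$I=\int\kappa\,\big(\beta^{-1}\operatorname{div}(xw)+w\big)-J.\tag{15}$$
Since $\operatorname{div}(xw)\le(2+|x|)w$, it follows that $I\le C(A+A^{3/2})$.

Next, $w(s)\le1+\varepsilon sw(s)$, so $(sw)'\le1+2\varepsilon sw$. Therefore
$$(1+r)w(r)\le1+2rw(r)\le1+2r+4\varepsilon\int_0^rsw(s)\,ds.$$
Integrate against $\kappa$. With $A_0=\int(1+2|x|)\kappa$, this gives
$$A(L)\le A_0+2\varepsilon I\le A_0+C\varepsilon\big(A(L)+A(L)^{3/2}\big).$$
For small fixed $\varepsilon$, this excludes the value $A(L)=2A_0$. Since $A(0)\le A_0$, continuity gives $A(L)<2A_0$ for all $L$. Thus $\int e^{\varepsilon|x|}\kappa<\infty$.

The gradient bound gives $\kappa(x)^3\le C\int_{|y-x|<1}\kappa$ for $|x|\ge2$. So $\kappa$ decays exponentially pointwise.

Finally, take $L=0$ in (15). Symmetrizing in $x$ and $y$ gives $J=\frac12\iint\tau=\int\kappa$. Hence $\int|x|^2\kappa=I=2/(\pi\beta)$. This proves (b).

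### 4.4 Mixing

We use Newman's covariance argument [N]. By approximation, assume that $A,B$ are bounded and that $E,F$ depend on the counts in finite partitions of $A,B$. Then $X_\infty(A)\pm1_E$ and $X_\infty(B)\pm1_F$ are nondecreasing functions of these counts.

Negative association passes to $X_\infty$. Adding the four resulting covariance inequalities in pairs gives
$$|\operatorname{Cov}(1_E,1_F)|\le-\operatorname{Cov}(X_\infty(A),X_\infty(B))=\int_A\int_B\kappa(x-y)\,dy\,dx.$$
Now (c) follows from (b), after decreasing $c$. ∎

## 5. Proof of Theorem 4

**Part (a).** Since $\int\kappa=1/\pi$,
$$\operatorname{Var}X_\infty(RA)=R^2\int\kappa(x)\,|A\setminus(A+x/R)|\,dx.$$
The quantity $R|A\setminus(A+x/R)|$ is at most $|x|\operatorname{Per}(A)$. It tends to $\frac12\int_{\partial A}|x\cdot\mathbf n|$, where $\mathbf n$ is the unit normal. Dominated convergence and the rotation invariance of $\kappa$ give (a).

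**Part (b).** The means differ by at most $2/(\beta\delta)$, by (11). For the variances, sum Lemma 8(d) from $N$ to infinity.

**Part (c).** Let $Y=X_\infty(B_R)$, so that $\sigma^2\sim2\pi c_\beta R$. For $\frac12<\alpha<1$ we have $\sigma\ll R^\alpha\ll\sigma^2$. Then (3) and the Gärtner–Ellis theorem give the rate $R^{2\alpha}/2\sigma^2$, as claimed.

Now fix $\alpha>1$. Tilt the law of $X_\infty$ by $e^{tY}$, and write the tilted mean as $R^2+Q$. Then $Q$ is continuous and strictly increasing in $t$. Define
$$\phi(Q)=\beta\int_R^{\sqrt{R^2+Q}}(R^2+Q-r^2)\frac{dr}r=\frac\beta2\Big[(R^2+Q)\log\Big(1+\frac Q{R^2}\Big)-Q\Big].$$

**Lemma 9.** *Let $R$ be large, $-R^2/4\le Q\le2R^\alpha$, $b=1+|Q|/R$ and $0<\delta<\frac12$. Then, with $C=C(\alpha,\beta)$,*
$$\phi(Q)-Cb\log R\le|t|\le\phi\Big(\frac Q{1-\delta}\Big)+\log\frac1\delta+Cb\log R.$$

*Proof.* Assume $t\ne0$. Let $\varrho_N$ and $\varrho$ be the radial intensities of $X_N$ and $X_\infty$, each tilted by its count in $B_R$. Expanding the tilt in correlation functions shows that $\varrho_N\to\varrho$ boundedly. Put $q(r)=\int_{B_r}\varrho-r^2$, so that $q(R)=Q$.

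Call the side of the circle $|x|=R$ favoured by the tilt *dense*, and the other side *dilute*. Negative association and the fixed particle number give $\varrho_N\le\rho_N$ on the dilute side and $\varrho_N\ge\rho_N$ on the dense side. Also $\int(\varrho_N-\rho_N)=0$. In the limit, $\pi\varrho\le1$ on the dilute side, $\pi\varrho\ge1$ on the dense side, and $q(r)$ lies between $0$ and $Q$ for every $r$.

The tilted finite system is again a gas, and it satisfies (13) off the circle. By Lemma 8(a), $\varrho_N(y)-\varrho_N(x,y)/\varrho_N(x)$ is a probability density in $y$, and it is bounded by $\varrho_N(y)$. Passing to the limit in integrated form, we find, for $r=|x|\ne R$,
$$\Big|(\log\varrho)'(r)-\frac{\beta q(r)}r\Big|\le\beta+\beta\int_{|y-x|<1}\frac{\varrho(y)}{|x-y|}\,dy,\qquad\varrho(R-)=e^t\varrho(R+).\tag{16}$$

We next show that $M=\sup\varrho\le R^C$. Suppose that $a$ is at distance more than $1$ from the circle. On the unit disc about $a$, the function $\varrho_N(x)e^{\beta|x-a|^2/2}$ is an average of functions $|F|^\beta$ with $F$ holomorphic, so it is subharmonic. Hence
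$$\varrho(a)\le C\int_{|x-a|<1}\varrho\le C(1+|Q|).$$
For $r\ge R/2$, the bound on $q$ gives $\int_{r-1}^{r+1}\varrho(s)\,ds\le Cb$. So the right side of the inequality in (16) is at most
$$C+C\int_{r-1}^{r+1}\varrho(s)\log\frac2{|s-r|}\,ds\le Cb\log(2+M).$$
Thus $\log\varrho$ has Lipschitz constant $Cb\log(2+M)$ near the circle, on each side. If $M$ is attained within distance $1$ of the circle, possibly as a one-sided limit, the integral bound forces $M\le Cb^2\log(2+M)$. In either case $M\le R^C$.

The error in (16) is therefore $O(b\log R)$ within distance $1$ of the circle. It is $O(1)$ elsewhere on the dilute side.

On the dilute side, put $f=-\log(\pi\varrho)\ge0$ and $u=|r^2-R^2|$. The jump condition gives $f(R)=|t|+O(\log R)$. For $u\le2|Q|$ we have $|r-R|\le2b$, so
$$f(R)-f(r)=\beta\Big|\int_R^rq(s)\frac{ds}s\Big|+O(b\log R),\qquad\frac{d|q|}{du}=-(1-e^{-f}).$$
For the lower bound, use $|q|\ge|Q|-u$ and $f\ge0$, and integrate up to $u=|Q|$.

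For the upper bound, integrate up to the first point where $e^{-f}\ge\delta$. Until then $|q|\le|Q|-(1-\delta)u$. Since $q$ cannot change sign, this point occurs at some $u\le|Q|/(1-\delta)$. The integral term is thus at most $(1-\delta)\phi(Q/(1-\delta))$. ∎

The upper bound in Lemma 9 shows that every $Q\in[-R^2/4,2R^\alpha]$ is attained by some $t=t(Q)$. In this range,
$$\phi(Q)\ge c\min(Q^2/R^2,|Q|),\qquad\phi(Q/(1-\delta))\le(1+C\delta)\phi(Q).$$
Hence $|t(Q)|\sim\phi(Q)$ uniformly on the part of the range where $|Q|\ge R\log^2R$.

The Legendre transform of $\log\mathbb Ee^{t(Y-R^2)}$ is $\mathcal I(Q)=\int_0^Qt(v)\,dv$. The values $|v|\le R\log^2R$ contribute only $O(R\log^6R)$. For $|Q|\sim R^\alpha$, with $Q>0$ when $\alpha>2$, we conclude that
$$\mathcal I(Q)\sim\frac{\beta|Q|^3}{12R^2}\quad(1<\alpha<2),\qquad\mathcal I(Q)\sim\frac\beta4Q^2\log\frac Q{R^2}\quad(\alpha>2).$$
Chernoff's inequality gives the required upper bound on the probability. When $\alpha>2$, the lower tail is empty.

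For the lower bound, note that the tilted count is a limit of Bernoulli sums, with variance at most $R^C$. Use (2) if this variance is large, and Chebyshev's inequality otherwise. For an absolute constant $C_0$, the tilted count lies within $C_0$ of its mean with probability at least $R^{-C}$. Take $Q=R^\alpha+C_0$ and undo the tilt:
$$\mathbb P(Y\ge R^2+R^\alpha)\ge R^{-C}e^{-\mathcal I(Q)-C_0t(Q)}=e^{-(1+o(1))\mathcal I(Q)}.\qquad∎$$

## 6. Proof of Theorem 5

We use the discrete Prékopa–Leindler inequality of Klartag–Lehec, in the multidimensional form [HKS, Theorem 1.2]. If $F,G,H:\mathbb Z^m\to[0,\infty)$ satisfy
$$F(x)G(y)\le H\big(\lfloor\tfrac{x+y}2\rfloor\big)H\big(\lceil\tfrac{x+y}2\rceil\big)\quad\text{for all }x,y,$$
with coordinatewise rounding, then $(\sum F)(\sum G)\le(\sum H)^2$.

Log-concavity, including the absence of internal zeros, is preserved by weak limits. By the discretization in §2.3, we may assume that $\mu$ has finite support $x_1<\dots<x_m$. The possible values of $X(J)$ then form an interval of integers.

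Encode an $N$-subset $S$ by its height function $h_S(j)=|S\cap\{1,\dots,j\}|$. For two such sets $S,S'$, the floor and ceiling of $(h_S+h_{S'})/2$ are height functions of $N$-subsets $S_-,S_+$. These have the same multiset union as $S,S'$. In every interval, their counts have the same sum as those of $S,S'$ and differ by at most one.

For $0<d\le L:=x_m-x_1$,
$$\log\frac Ld=\int_0^L\frac{(t-d)_+}{t^2}\,dt+\frac{(L-d)_+}L.$$
Moreover, $(t-|x-y|)_+$ is the measure of the set of $s$ for which $(s,s+t]$ contains both $x$ and $y$. So there is a positive measure $\nu$ on intervals such that
$$\binom N2\log L-\log\Delta_S=\int\binom{\#\{i\in S:x_i\in I\}}2\,d\nu(I).$$
Convexity of $k\mapsto\binom k2$ now gives $\Delta_S\Delta_{S'}\le\Delta_{S_-}\Delta_{S_+}$.

Put $F_k(h_S)=\Delta_S^\beta\prod_{i\in S}\mu(\{x_i\})$ when $S$ has $k$ points in $J$, and let $F_k$ vanish elsewhere on $\mathbb Z^m$. If $S,S'$ have $k-1$ and $k+1$ points in $J$, then $S_-$ and $S_+$ both have $k$. The inequality of [HKS] therefore applies to $F_{k-1},F_{k+1},F_k$. It gives
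$$\mathbb P(X(J)=k-1)\,\mathbb P(X(J)=k+1)\le\mathbb P(X(J)=k)^2.$$

The $\mathrm{Sine}_\beta$ process is the bulk limit of Gaussian $\beta$-ensembles [VV], so $Y_L$ is log-concave. By [KVV, Theorem 17], $(Y_L-L)/s_L$ converges in law to a standard normal variable. For log-concave laws with diverging scale, convergence to the normal law implies the uniform local limit theorem [B]. ∎

The same argument upgrades every CLT with diverging scale for interval counts of a gas on the line to an LCLT. This includes the CLTs of [BMP] for general one-cut potentials.

The planar results here stop at $\beta=2$. Whether interval counts on the line have real-rooted generating functions for all $\beta>2$ is not settled here.
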